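\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}

\title{A Microscopic Density Estimate for the Gravitational $N$-Body Problem:\\
Mean-Field Limit and Propagation of Chaos for Least-Action Motions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the three-dimensional gravitational Vlasov--Poisson system from
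Newton's equations for point masses, along motions of least action. We use no
cutoff, no noise and no monokinetic assumption. The derivation rests on a
space--time density estimate that holds for every body and at every length
scale. It gives two results. First, the mean-field limit holds for all motions
that minimize the action locally in time, on any finite interval and for any
limiting datum. Second, every classical solution is reached in this way for a
short time, and sufficiently dispersed solutions for every finite time: an
independent sample of the datum can be corrected by $O(N^{-1/3})$ per particle,
on average, so that the exact Newtonian flow propagates chaos at the rate
$N^{-1/3}$. The case of uncorrected independent data remains open.
\end{abstract}

\section{Introduction}

\subsection{The Vlasov--Poisson system and Newton's equations}

Write $G(x)=|x|^{-1}$ and $K=\nabla G$ on $\R^3$. A system of $N\ge2$ stars of
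mass $1/N$ obeys
\begin{equation}\label{eq:N}
 \ddot X_i=\frac1N\sum_{j\ne i}K(X_i-X_j),\qquad 1\le i\le N.
\end{equation}
Put $Z_i=(X_i,\dot X_i)$. As $N\to\infty$, the empirical measure
$\mu_N(t)=\frac1N\sum_i\delta_{Z_i(t)}$ is expected to approach a solution of
the gravitational Vlasov--Poisson system
\begin{equation}\label{eq:VP}
 \partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad
 E=\nabla\Phi,\qquad \Phi=G*\rho,\qquad \rho=\int f\dd v .
\end{equation}

The Cauchy problem for \eqref{eq:VP} is now well understood. Classical
solutions with compactly supported data are global \cite{Pf,LP,Rein}. Wang
\cite{Wang} proved the critical estimate $\rho\in L^2_{t,x}$ for bounded
finite-energy weak solutions and deduced that they conserve energy. Uniqueness
holds when $\rho$ is bounded \cite{LoeperU}, and it fails in the finite-energy
class \cite{HWX}.

Much less is known about the passage from \eqref{eq:N} to \eqref{eq:VP}. The
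classical theory \cite{BH,Dob} requires a Lipschitz force. Hauray and Jabin
\cite{HJ} treated singularities $|x|^{-\alpha}$ with $\alpha<1$, and Bresch,
Duerinckx and Jabin \cite{BDJ} treated locally square-integrable forces, which
allows $\alpha<3/2$. Duerinckx and Jabin \cite{DJ} reached the Coulomb force in
two dimensions. In three dimensions, Nam and Nguyen \cite{NN} cover all
sub-Coulomb forces in the presence of microscopic noise, and they describe the
Coulomb case as an outstanding open problem.

The results known to us for $\alpha=2$ modify the dynamics or exclude velocity
dispersion. They use an $N$-dependent cutoff \cite{LaP,FP}, or add diffusion
\cite{FW}, or assume repulsion and a single velocity at each point
\cite{Serfaty}. We know of no derivation of \eqref{eq:VP} from the unmodified
attractive system \eqref{eq:N} for general velocity distributions, even for
specially prepared particle data.

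We obtain such a derivation by using the variational structure of
\eqref{eq:N}. Its solutions on an interval $I$ are the collision-free critical
points of
\begin{equation}\label{eq:action}
 \A(X)=\int_I\Big(\frac1{2N}\sum_i|\dot X_i|^2
       +\frac1{2N^2}\sum_{i\ne j}G(X_i-X_j)\Big)\dd t .
\end{equation}
Minimizers of $\A$ are a standard tool of celestial mechanics
\cite{Marchal,Chenciner,FT}, and the action principle underlies Peebles'
reconstruction of galaxy orbits \cite{Peebles}.

Two earlier works on the continuum limit are close to ours. Gladbach and Kepka
\cite{GK} connect $N$-particle action minimizers with Vlasov equations for
regular interactions. Loeper \cite{LoeperR} minimizes the gravitational action
of a fluid between two densities and obtains interior density bounds.

\subsection{The density mechanism}

The obstacle in the mean-field limit is the force exerted by very close
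neighbours. In the continuum this force is controlled by integrability of
$\rho$. The estimate of \cite{Wang} provides such integrability, but it uses a
bound on $\|f\|_\infty$, which has no meaning for an empirical measure.

We replace that bound by minimality. Displace one body over a sphere of radius
$r$ and average its action over the direction of the displacement. The kinetic
part increases by $O(r^2)$. By Newton's theorem, the potential part loses
exactly the portion of $G$ that lies above $1/r$. This averaging is Marchal's
device for excluding collisions \cite{Marchal}. Our observation is that it is
uniform in $N$ and has the scaling of a density bound. It yields
\begin{equation}\label{eq:intro}
 \frac1N\sum_{j\ne i}\big|\{t\in[0,T]:|X_i(t)-X_j(t)|<s\}\big|\le\Lambda s^3
 \qquad\text{for every $i$ and every $s>0$},
\end{equation}
with $\Lambda$ independent of $N$ and of the motion.

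Averaged over $i$, \eqref{eq:intro} is a microscopic form of
$\rho\in L^2_{t,x}$. For each fixed $i$, it shows that all neighbours within
distance $r$ transfer an impulse of only $O(r)$. This is enough to pass to the
limit.

To reach a prescribed solution, we sample its characteristics and minimize
$\A$ between their endpoints. Positivity of the Coulomb energy keeps the
minimizer near the sample. The microscopic $L^2_{t,x}$ estimate then controls
the forces, and hence the velocities at every time.

\subsection{Main results}

Fix $T,\tau>0$, and set
\[
 I=[-\tau,T+\tau],\qquad \ell=T+2\tau,\qquad
 \Lambda=\frac{24}\tau\Big(1+\frac{3T}\tau\Big).
\]

\begin{definition}\label{def:min}
A path $X\in H^1(I;\R^{3N})$ with $\A(X)<\infty$ is a \emph{$\tau$-minimizing
motion} if the following holds for every $i$ and every interval $J\subset I$
of length $\tau$. The path $X_i|_J$ minimizes
\begin{equation}\label{eq:own}
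 \int_J\Big(\frac12|\dot\gamma|^2+\frac1N\sum_{j\ne i}G(\gamma-X_j)\Big)\dd t
\end{equation}
among the $H^1$ paths $\gamma$ with the same endpoints.
\end{definition}

Every minimizer of $\A$ with fixed endpoints is $\tau$-minimizing, and such
minimizers join any two collision-free configurations. Every $\tau$-minimizing
motion is a collision-free classical solution of \eqref{eq:N} in the interior
of $I$; see Corollary~\ref{cor:nocoll}.

Our first theorem puts no restriction on $T$ or on the limiting datum.
Lagrangian solutions are defined in Section~\ref{sec:prelim}. They may be
measures, and they include the classical solutions.

\begin{theorem}[Mean-field limit]\label{thm:limit}
Consider $\tau$-minimizing motions of $N$ bodies.
\begin{enumerate}
\item[\rm(i)] Suppose that $N\to\infty$ and that $\mu_N(0)$ converges narrowly
to a probability measure $f_0$. Along a subsequence, $\mu_N(t)$ converges
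narrowly, uniformly in $t\in[0,T]$, to a Lagrangian solution of \eqref{eq:VP}
with datum $f_0$ and
\[
 \int_0^T\!\!\int_{\R^3}\rho^2\dd x\dd t\le\frac{6\Lambda}\pi .
\]
If the initial kinetic energies converge to that of $f_0$, assumed finite,
then the energy $\frac12\int|v|^2\dd f-\frac12\int\Phi\dd\rho$ equals a
constant for almost every $t$.
\item[\rm(ii)] Let $f$ be any Lagrangian solution on $[0,T]$ with bounded
$\rho$. There are $\theta,\varepsilon_0>0$, depending only on $T$, $\tau$ and
$\|\rho\|_\infty$, such that, for every $N$, if
$W_1(\mu_N(0),f(0))\le\varepsilon_0$, then
\[
 \sup_{0\le t\le T}W_1(\mu_N(t),f(t))\le W_1(\mu_N(0),f(0))^\theta .
\]
\end{enumerate}
\end{theorem}

Our second theorem constructs minimizing motions that approximate a given
solution. It assumes that, for some $\kappa\in(0,1)$,
\begin{equation}\label{eq:NF}
 \int_I\|\nabla E(t)\|_\infty\,\eta^2\dd t\le(1-\kappa)\int_I\dot\eta^2\dd t
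 \qquad\text{for all }\eta\in H^1_0(I).
\end{equation}
This non-focusing condition holds if either
\begin{equation}\label{eq:suff}
 \ell^2\sup_{t\in I}\|\nabla E(t)\|_\infty<\pi^2
 \qquad\text{or}\qquad
 \int_I(t+\tau)\|\nabla E(t)\|_\infty\dd t<1 .
\end{equation}

\begin{theorem}[Propagation of chaos]\label{thm:chaos}
Let $f$ be a Lagrangian solution on $I$ with bounded $\rho$, with $E$ and
$\nabla E$ bounded and continuous, and satisfying \eqref{eq:NF}. Let
$z_1,\dots,z_N$ be independent with law $f_0=f(0)$, and let $\bar Z_i$ be the
characteristic of $f$ with $\bar Z_i(0)=z_i$.

There is a collision-free solution $Z=(Z_1,\dots,Z_N)$ of \eqref{eq:N} on $I$
that minimizes $\A$ between its endpoints, depends on the sample in a Borel and
permutation-equivariant way, and has the following properties.
\begin{enumerate}
\item[\rm(i)] For every $i$, with $C$ independent of $N$,
\begin{equation}\label{eq:rate}
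 \Ex\sup_{0\le t\le T}|Z_i(t)-\bar Z_i(t)|\le CN^{-1/3}.
\end{equation}
In particular, the law $F_{N,k}(t)$ of $(Z_1(t),\dots,Z_k(t))$ satisfies
\[
 W_1\big(F_{N,k}(t),f(t)^{\otimes k}\big)\le CkN^{-1/3},
 \qquad 1\le k\le N,\quad 0\le t\le T.
\]
\item[\rm(ii)] If $f_0$ has a density, then $Z(0)$ has a density $F_N$, and
\begin{equation}\label{eq:density}
 F_N(Z(0))\le\vartheta^N\prod_{i=1}^Nf_0(z_i)\qquad\text{almost surely}.
\end{equation}
Here $\vartheta\ge1$ is independent of $N$. If
$\ell^2\|\nabla E\|_\infty\le1$, one may take
$\vartheta=1+C\ell^2\|\nabla E\|_\infty$ with an absolute constant $C$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Classical solutions]\label{cor:classical}
Let $0\le g\in C^1_c(\R^6)$ have mass one. Theorem~\ref{thm:chaos} applies to
the classical solution with $f_0=g$ when $T$ and $\tau$ are small enough. For
all large $\lambda$, it applies for every $T>0$, with $\tau=1/\lambda$, to the
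solution with $f_0(x,v)=\lambda^{-3}g(x,v/\lambda)$.
\end{corollary}

\begin{corollary}[Size of the set of good data]\label{cor:entropy}
In Theorem~\ref{thm:chaos}, suppose that $f_0$ has a finite first moment and
that $\log f_0$ is Lipschitz. Then the relative entropy satisfies
\[
 H(F_N\,|\,f_0^{\otimes N})\le N\log\vartheta+CN^{2/3}.
\]
Moreover, for every $\varepsilon>0$, independent data of law $f_0$ generate a
collision-free solution of \eqref{eq:N} with
$\sup_{[0,T]}W_1(\mu_N(t),f(t))\le\varepsilon$ with probability at least
$\vartheta^{-N}e^{-o(N)}$.
\end{corollary}

\begin{remark}[Scope of the results]
The dynamics in both theorems is exactly \eqref{eq:N}, but the initial data are
selected. The average correction in \eqref{eq:rate} is of the order of the mean
distance between particles. It correlates the particles and depends on $I$.

We do not prove that uncorrected independent data propagate chaos with
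probability tending to one. That problem remains open. We also do not construct
approximations of a given solution beyond the times allowed by \eqref{eq:NF},
and we do not treat the repulsive sign, for which the action is unbounded
below.
\end{remark}

\paragraph{Notation and conventions.}
We write $X_{ij}=X_i-X_j$ and $\rho_N=\frac1N\sum_i\delta_{X_i}$, and we set
$K(0)=0$. Phase space carries the norm $|(x,v)|=|x|+|v|$, product spaces carry
the sum of these norms, and $W_1$ is the corresponding Wasserstein distance.
The ball $B_s$ is open. Constants $C$ may change from line to line and never
depend on $N$ or on the smoothing radius $r$.

Section~\ref{sec:prelim} collects the kernel estimates.
Section~\ref{sec:density} proves \eqref{eq:intro}. Theorem~\ref{thm:limit} is
proved in Section~\ref{sec:limit}, and Theorem~\ref{thm:chaos} and its
corollaries in Section~\ref{sec:chaos}.

\section{Preliminaries}\label{sec:prelim}

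\subsection{Lagrangian solutions}

\begin{definition}
Let $P$ be a Borel probability measure on $C^1(J;\R^3)$, where $J$ is a compact
interval. Let $f(t)$ and $\rho(t)$ be the laws of $(\gamma(t),\dot\gamma(t))$
and $\gamma(t)$ under $P$, and let $E=K*\rho$. We call $P$, or simply $f$, a
\emph{Lagrangian solution} if
\[
 \int_J\iint|x-y|^{-2}\dd\rho(t,x)\dd\rho(t,y)\dd t<\infty
\]
and $P$-almost every $\gamma$ satisfies $\ddot\gamma=E(t,\gamma)$ in integrated
form.
\end{definition}

By the chain rule, such an $f$ solves \eqref{eq:VP} in distributions. If $E$ is
Lipschitz in $x$, then $f$ is transported by the characteristic flow, which
preserves Lebesgue measure.

\subsection{Smoothed kernels}

For $r>0$ define
\[
 \chi_r=|B_r|^{-1}\one_{B_r},\qquad G_r=G*\chi_r*\chi_r,\qquad
 K_r=\nabla G_r,\qquad m_r(x)=\max(|x|,r)^{-3}.
\]

\begin{lemma}[Kernel estimates]\label{lem:kernel}
We have $G_r(0)\le C/r$, $|K_r(x)|\le C|x|\,m_r(x)$, and, for $x\neq0$,
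\begin{equation}\label{eq:short}
 0\le G-G_r\le|x|^{-1}\one_{B_{2r}},\qquad
 |K-K_r|\le|x|^{-2}\one_{B_{2r}}.
\end{equation}
For all $p,q\in\R^3$,
\begin{equation}\label{eq:lip}
 |K_r(p)-K_r(q)|\le C|p-q|\big(m_r(p)+m_r(q)\big).
\end{equation}
For every finite signed measure $\sigma$,
\begin{equation}\label{eq:pos}
 \iint G_r(x-y)\dd\sigma(x)\dd\sigma(y)=\frac1{4\pi}\|K*\chi_r*\sigma\|_2^2 .
\end{equation}
\end{lemma}

\begin{proof}
The function $\chi_r*\chi_r$ is a radial probability density bounded by
$|B_r|^{-1}\one_{B_{2r}}$. Newton's theorem gives \eqref{eq:short} and
$K_r(x)=-M(|x|)\,x/|x|^3$, where $M(s)$ is the mass of $\chi_r*\chi_r$ in
$B_s$. We have $M(s)\le\min(1,s^3/r^3)$ and
$0\le M'(s)\le3s^2r^{-3}\one_{s\le2r}$. Hence $|K_r|\le C|x|m_r$ and
$|\nabla K_r|\le Cm_r$. The bound on $G_r(0)$ follows by scaling.

If $|p|\le|q|$, join $p$ to $q$ by a circular arc on $\{|x|=|p|\}$ followed by
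a radial segment. This curve has length at most $C|p-q|$ and stays in
$\{|x|\ge|p|\}$, which proves \eqref{eq:lip}. Finally, \eqref{eq:pos} follows
from $-\Delta G=4\pi\delta_0$ and Plancherel's theorem.
\end{proof}

\begin{lemma}[Consequences of a density bound]\label{lem:cake}
Let $\nu$ be a positive measure on $\R^3$ of mass at most $T$, with
$\nu(B_s)\le\Lambda's^3$ for all $s>0$. For $0<r\le1$,
\[
 \int|K-K_r|\dd\nu\le6\Lambda'r,\qquad
 \int(G-G_r)\dd\nu\le6\Lambda'r^2,\qquad
 \int m_r\dd\nu\le T+3\Lambda'\log\frac1r .
\]
\end{lemma}

\begin{proof}
For $k=1,2$, the layer-cake formula gives
\[
 \int_{B_R}|x|^{-k}\dd\nu=R^{-k}\nu(B_R)+k\int_0^Rs^{-k-1}\nu(B_s)\dd s
 \le\frac3{3-k}\Lambda'R^{3-k}.
\]
Take $R=2r$ and use \eqref{eq:short}. For the last estimate, split
$\int m_r\dd\nu=3\int_r^\infty s^{-4}\nu(B_s)\dd s$ at $s=1$.
\end{proof}

\section{The microscopic density estimate}\label{sec:density}

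\subsection{The averaging inequality}

\begin{proposition}\label{prop:average}
Let $X$ be $\tau$-minimizing, let $J\subset I$ be an interval of length $\tau$,
and let $0\le\eta\in H^1_0(J)$. For every $i$,
\begin{equation}\label{eq:average}
 \frac1N\sum_{j\ne i}\int_J\Big(\frac1{|X_{ij}|}-\frac1\eta\Big)_+\dd t
 \le\frac12\int_J\dot\eta^2\dd t .
\end{equation}
\end{proposition}

\begin{proof}
For each unit vector $\omega$, the path $X_i+\eta\,\omega$ is a competitor in
\eqref{eq:own}. Average the resulting inequality over $\omega\in S^2$. The
cross term $\dot\eta\,\omega\cdot\dot X_i$ has mean zero, so the kinetic term
increases by $\frac12\int\dot\eta^2$. By Newton's theorem, the mean of
$G(X_{ij}+\eta\omega)$ is $\min(|X_{ij}|^{-1},\eta^{-1})$. Tonelli's theorem
therefore gives
\[
 \frac1N\sum_{j\ne i}\int_J\frac{\dd t}{|X_{ij}|}
 \le\frac12\int_J\dot\eta^2\dd t
 +\frac1N\sum_{j\ne i}\int_J\min\Big(\frac1{|X_{ij}|},\frac1\eta\Big)\dd t .
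\]
The left side is finite because $\A(X)<\infty$. Subtracting the last term
proves \eqref{eq:average}.
\end{proof}

Suppose that $0\le\eta_0\in H_0^1(J)$ equals $1$ on an interval $J'$, and take
$\eta=2s\eta_0$. The integrand in \eqref{eq:average} is at least $1/(2s)$
whenever $t\in J'$ and $|X_{ij}(t)|<s$. Thus
\begin{equation}\label{eq:count}
 \frac1N\sum_{j\ne i}\big|\{t\in J':|X_{ij}(t)|<s\}\big|
 \le4s^3\int_J\dot\eta_0^2\dd t .
\end{equation}

The next statement is essentially Marchal's theorem
\cite{Marchal,Chenciner,FT}. We include the proof because it follows quickly
from \eqref{eq:count}.

\begin{corollary}[Absence of collisions]\label{cor:nocoll}
A $\tau$-minimizing motion is a collision-free classical solution of
\eqref{eq:N} in the interior of $I$. Any two collision-free configurations are
joined by a minimizer of $\A$, and every such minimizer is a collision-free
classical solution on all of $I$.
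\end{corollary}

\begin{proof}
Suppose that $X_{ij}(t_0)=0$ at an interior time. Since $X\in H^1$, we have
$|X_{ij}(t)|\le c_1|t-t_0|^{1/2}$ for some $c_1>0$. Choose $J$ and $\eta_0$ so
that $J'$ is a neighbourhood of $t_0$. For small $s$, the left side of
\eqref{eq:count} is at least $2s^2/(Nc_1^2)$. This contradicts
\eqref{eq:count} as $s\to0$. Hence there are no interior collisions, and the
Euler--Lagrange equations of \eqref{eq:own} give \eqref{eq:N}.

The collision-free configurations form a connected open set, so any two are
joined by a path of finite action. The action is coercive on paths with fixed
endpoints, and it is weakly lower semicontinuous in $H^1$ by Fatou's lemma. A
minimizer therefore exists. It is $\tau$-minimizing and has no collision at
either endpoint, so the last assertion follows.
\end{proof}

\subsection{The density estimate}

\begin{theorem}[Microscopic density estimate]\label{thm:density}
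Every $\tau$-minimizing motion satisfies \eqref{eq:intro}. Consequently, for
every $i$ and $0<r\le1$,
\begin{align}
 \frac1N\sum_{j\ne i}\int_0^T|K-K_r|(X_{ij})\dd t&\le6\Lambda r,
 \label{eq:force}\\
 \frac1N\sum_{j\ne i}\int_0^Tm_r(X_{ij})\dd t&\le T+3\Lambda\log\frac1r,
 \label{eq:tidal}\\
 \int_0^T\|\rho_N*\chi_r\|_2^2\dd t&\le\frac{6\Lambda}\pi+\frac T{N|B_r|}.
 \label{eq:L2}
\end{align}
\end{theorem}

\begin{proof}
Cover $[0,T]$ by at most $1+3T/\tau$ consecutive intervals $J'$ of length
$\tau/3$, starting at $0$. Each is the middle third of an interval
$J\subset I$. Let $\eta_0$ equal $1$ on $J'$, vanish on $\partial J$, and be
affine on the two outer thirds. Then $\int\dot\eta_0^2=6/\tau$, and summing
\eqref{eq:count} gives \eqref{eq:intro}.

Apply Lemma~\ref{lem:cake} to
$\nu=\frac1N\sum_{j\ne i}\int_0^T\delta_{X_{ij}(t)}\dd t$. This gives
\eqref{eq:force} and \eqref{eq:tidal}. Finally,
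\[
 \|\rho_N*\chi_r\|_2^2=\frac1{N^2}\sum_{i,j}(\chi_r*\chi_r)(X_{ij})
 \le\frac1{N^2|B_r|}\sum_{i,j}\one_{|X_{ij}|<2r}.
\]
Integrate in time, separate the terms with $i=j$, and use
$(2r)^3/|B_r|=6/\pi$.
\end{proof}

\begin{remark}[What minimality selects]
Two bodies that pass within distance $s/2$ at bounded relative speed remain
within distance $s$ for a time of order $s$. By \eqref{eq:intro}, this forces
$s\gtrsim N^{-1/2}$. Heuristically, a fixed fraction of independent particles
has closer encounters. This is why a correction of the sample is needed in
Theorem~\ref{thm:chaos}.
\end{remark}

\section{The mean-field limit}\label{sec:limit}

\subsection{Compactness}

\begin{proof}[Proof of Theorem~\ref{thm:limit}(i)]
\emph{Step 1: tightness.}
By \eqref{eq:force} and $|K_r|\le Cr^{-2}$,
\[
 |\dot X_i(t)-\dot X_i(s)|\le6\Lambda r+C|t-s|r^{-2},\qquad s,t\in[0,T].
\]
Taking $r=\min(1,|t-s|^{1/3})$ gives
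\begin{equation}\label{eq:holder}
 |\dot X_i(t)-\dot X_i(s)|\le C|t-s|^{1/3}.
\end{equation}
The initial measures are tight. By Arzel\`a--Ascoli, the measures
$P_N=\frac1N\sum_i\delta_{X_i}$ are therefore tight on $C^1([0,T];\R^3)$.
Extract a subsequence converging narrowly to $P$, with marginals $f(t)$ and
$\rho(t)$. Then $\mu_N(t)\to f(t)$ uniformly in $t$ in the bounded Lipschitz
distance.

\emph{Step 2: the limiting density.}
The functional
$(\gamma,\gamma')\mapsto|\{t:|\gamma(t)-\gamma'(t)|<s\}|$ is lower
semicontinuous. Its integral against $P_N\otimes P_N$ is at most
$\Lambda s^3+T/N$. Hence
\begin{equation}\label{eq:limitcount}
 \int_0^T\iint\one_{|x-y|<s}\dd\rho(t,x)\dd\rho(t,y)\dd t\le\Lambda s^3 .
\end{equation}
As in the proof of \eqref{eq:L2}, this gives
$\int_0^T\|\rho*\chi_r\|_2^2\dd t\le6\Lambda/\pi$. Letting $r\to0$ proves the
stated $L^2$ bound. The layer-cake formula and \eqref{eq:limitcount} also give
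the integrability required of a Lagrangian solution.

\emph{Step 3: the equation.}
Since $K_r(0)=0$, \eqref{eq:force} implies, for each $t$,
\[
 \int\Big|\dot\gamma(t)-\dot\gamma(0)
 -\int_0^t(K_r*\rho_N)(s,\gamma(s))\dd s\Big|\dd P_N\le6\Lambda r .
\]
For fixed $r$, the fields $K_r*\rho_N$ converge uniformly to $K_r*\rho$, since
$K_r$ is bounded and Lipschitz. The same inequality therefore holds with $P$
and $\rho$. By \eqref{eq:limitcount} and Lemma~\ref{lem:cake}, replacing $K_r$
by $K$ costs at most $6\Lambda r$. Let $r\to0$, and then use rational $t$ and
continuity. We conclude that $P$ is a Lagrangian solution.

\emph{Step 4: the energy.}
Under the additional hypothesis, $|v|^2$ is uniformly integrable for
$\mu_N(0)$. By \eqref{eq:holder}, the same holds for $\mu_N(t)$. Thus the
kinetic energies converge boundedly on $[0,T]$.

For fixed $r$, the quantities $N^{-2}\sum_{i\ne j}G_r(X_{ij})$ converge
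boundedly to $\iint G_r(x-y)\dd\rho\dd\rho$. By Lemma~\ref{lem:cake}, replacing
$G_r$ by $G$ changes either expression by at most $6\Lambda r^2$ in
$L^1(0,T)$. The energies of the $N$-body motions therefore converge in
$L^1(0,T)$ to the energy of $f$. Each of them is constant in time, so the limit
is constant almost everywhere.
\end{proof}

\subsection{Stability}

We use Dobrushin's coupling method \cite{Dob}. Theorem~\ref{thm:density} plays
the part of the discrete density bounds in \cite{HJ}. Since it is only
integrated in time, we apply it on intervals of length comparable to
$1/\log(1/r)$.

\begin{proof}[Proof of Theorem~\ref{thm:limit}(ii)]
\emph{Step 1: the coupling.}
Let $P$ be the path measure of $f$. Gluing an optimal plan at time $0$ to $P$
gives a probability measure $\Pi$ on pairs $\omega=(i,\gamma)$, whose marginals
are the uniform measure on $\{1,\dots,N\}$ and $P$. Put
\[
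 \xi=|X_i-\gamma|,\qquad \zeta=|\dot X_i-\dot\gamma|,\qquad
 D(t)=\int(\xi+\zeta)(t)\dd\Pi .
\]
Then $W_1(\mu_N(t),f(t))\le D(t)$, with equality at $t=0$. The velocity
increments of both families are uniformly bounded, so
$\int\sup_{[0,T]}(\xi+\zeta)\dd\Pi<\infty$.

\emph{Step 2: the force difference.}
Fix $0<r\le1/e$ and put $L=\log(1/r)$. With $\omega'=(j,\gamma')$,
\[
 \ddot X_i-\ddot\gamma=\int\big[K(X_{ij})-K(\gamma-\gamma')\big]\dd\Pi(\omega').
\]
Define
\begin{align*}
 p(\omega)&=\int\big(\one_{i\ne j}|K-K_r|(X_{ij})
       +|K-K_r|(\gamma-\gamma')\big)\dd\Pi(\omega'),\\
 k(\omega,\omega')&=\one_{i\ne j}\,m_r(X_{ij})+m_r(\gamma-\gamma'),
 \qquad h(\omega)=\int k(\omega,\omega')\dd\Pi(\omega').
\end{align*}
We claim that
\[
 |K_r(X_{ij})-K_r(\gamma-\gamma')|
 \le C\big(\xi(\omega)+\xi(\omega')\big)k(\omega,\omega').
\]
For $i\ne j$ this is \eqref{eq:lip}. For $i=j$ it follows from
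$|K_r(x)|\le C|x|m_r(x)$ and $|\gamma-\gamma'|\le\xi(\omega)+\xi(\omega')$.
Since $k$ is symmetric, we obtain
\begin{equation}\label{eq:diff}
 \int|\ddot X_i-\ddot\gamma|\dd\Pi\le\int(p+Ch\,\xi)\dd\Pi .
\end{equation}

For each $\omega$,
\begin{equation}\label{eq:ph}
 \int_0^Tp\dd t\le Cr,\qquad \int_0^Th\dd t\le CL .
\end{equation}
For the particle terms, this is \eqref{eq:force}--\eqref{eq:tidal}. For the
other terms, it is Lemma~\ref{lem:cake} with
$\Lambda'=\frac{4\pi}3T\|\rho\|_\infty$.

\emph{Step 3: iteration in time.}
Let $J\subset[0,T]$ be an interval with left endpoint $s$, and put
$\Xi=\int\sup_J\xi\dd\Pi$ and $\Upsilon=\int\sup_J\zeta\dd\Pi$. By
\eqref{eq:diff} and \eqref{eq:ph}, there is $C_1\ge1$ such that
\[
 \Xi\le\int\xi(s)\dd\Pi+|J|\Upsilon,\qquad
 \Upsilon\le\int\zeta(s)\dd\Pi+C_1r+C_1L\,\Xi .
\]
If $|J|\le(2C_1L)^{-1}$, the term containing $\Upsilon$ can be absorbed. Thus
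\[
 Q(t)=r+\int(L\xi+\zeta)(t)\dd\Pi
\]
satisfies $\sup_JQ\le C_2Q(s)$, for some $C_2\ge2$ independent of $r$.
Iterating gives $Q(t)\le C_2^{1+2C_1L(t-s)}Q(s)$ for $s\le t$.

Set $t_1=(8C_1\log C_2)^{-1}$. If $D(s)\le r$ and
$s\le t\le\min(T,s+t_1)$, then
\[
 D(t)\le Q(t)\le C_2r^{-1/4}\cdot2Lr\le r^{1/2},
\]
provided that $r\le r_0$, for some $r_0\in(0,1/e]$ depending only on $C_2$.
Apply this estimate $n=\lceil T/t_1\rceil$ times. The theorem follows with
$\theta=2^{-n}$ and $\varepsilon_0=r_0^{2^n}$.
\end{proof}

\section{Propagation of chaos}\label{sec:chaos}

Throughout this section, $f$ satisfies the hypotheses of
Theorem~\ref{thm:chaos}. We write $I=[a,b]$ and
$\bar Z_i=(\bar X_i,\dot{\bar X}_i)$.

\subsection{Choice of the motion}

Let $\mathcal O\subset\R^{6N}$ be the open set of states at time $a$ that
generate a collision-free solution on $I$. Let $\mathcal M\subset\mathcal O$
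consist of the states whose solution minimizes $\A$ between its endpoints. The
endpoint map
\[
 e:\mathcal O\to\R^{6N},\qquad e\big(X(a),\dot X(a)\big)=\big(X(a),X(b)\big),
\]
is smooth. By Corollary~\ref{cor:nocoll}, it maps $\mathcal M$ onto the set of
pairs of collision-free configurations.

The set $\mathcal M$ is relatively closed in $\mathcal O$. Indeed, let
minimizers $X^n$ converge to $X$ in this sense, and let $Y$ be a minimizer with
the endpoints of $X$. Add to $Y$ an affine function of time, tending to zero,
so that it has the endpoints of $X^n$. Since $Y$ is collision-free, the action
of this competitor tends to $\A(Y)$. Hence
$\A(X)=\lim\A(X^n)\le\A(Y)$.

Thus $\mathcal M$ is $\sigma$-compact, and $e|_{\mathcal M}$ has a Borel right
inverse $\mathsf s$. Permutations act freely on collision-free configurations.
We may therefore define $\mathsf s$ on a Borel fundamental domain and extend it
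equivariantly.

Since $\rho$ is bounded, the configurations $\bar X(a)$ and $\bar X(b)$ are
almost surely collision-free. We define $X$ to be the solution whose state at
time $a$ is $\mathsf s(\bar X(a),\bar X(b))$. It minimizes $\A$, and
\[
 u_i:=X_i-\bar X_i\in H_0^1(I;\R^3).
\]

\subsection{Comparison of actions}

For $\gamma\in H^1(I;\R^3)$, let
\[
 \mathsf a(\gamma)=\int_I\Big(\frac12|\dot\gamma|^2+\Phi(t,\gamma)\Big)\dd t
\]
be the action in the mean field. If $\bar\gamma$ is a characteristic and
$u\in H_0^1(I;\R^3)$, then the first variation of $\mathsf a$ at $\bar\gamma$
vanishes. Taylor's formula and \eqref{eq:NF} give
\begin{equation}\label{eq:coercive}
 \mathsf a(\bar\gamma+u)\ge\mathsf a(\bar\gamma)
 +\frac\kappa2\int_I|\dot u|^2\dd t .
\end{equation}

From now on $r=N^{-1/3}$, and
\[
 \mathcal H=K*\chi_r*(\rho_N-\rho).
\]
The next proof uses Onsager's smearing argument \cite{Onsager}, in the form
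familiar from modulated-energy estimates \cite{Serfaty}.

\begin{proposition}\label{prop:action}
The minimizer $X$ satisfies
\[
 \Ex\Big[\frac1N\sum_i\int_I|\dot u_i|^2\dd t
 +\int_I\|\mathcal H\|_2^2\dd t\Big]\le CN^{-2/3}.
\]
\end{proposition}

\begin{proof}
We have $G_r\le G$, $G_r(0)\le C/r$, and
$0\le\Phi-G_r*\rho\le C\|\rho\|_\infty r^2$. Using \eqref{eq:pos} with
$\sigma=\rho_N-\rho$, we find at each time that
\begin{align*}
 \frac1{2N^2}\sum_{i\ne j}G(X_{ij})
 &\ge\frac12\iint G_r(x-y)\dd\rho_N\dd\rho_N-\frac C{Nr}\\
 &=\frac1{8\pi}\|\mathcal H\|_2^2+\int G_r*\rho\dd\rho_N
   -\frac12\int G_r*\rho\dd\rho-\frac C{Nr}\\
 &\ge\frac1{8\pi}\|\mathcal H\|_2^2+\frac1N\sum_i\Phi(t,X_i)
   -\frac12\int\Phi\dd\rho-CN^{-2/3}.
\end{align*}
Put $V=\int_I\int\Phi\dd\rho\dd t$, which is finite and nonnegative. Add the
kinetic energy, integrate in time, and apply \eqref{eq:coercive}. This gives
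\[
 \A(X)\ge\frac1N\sum_i\mathsf a(\bar X_i)-\frac V2
 +\frac\kappa{2N}\sum_i\int_I|\dot u_i|^2\dd t
 +\frac1{8\pi}\int_I\|\mathcal H\|_2^2\dd t-CN^{-2/3}.
\]

On the other hand, $\A(X)\le\A(\bar X)$ by minimality. The kinetic terms cancel
in $\A(\bar X)-\frac1N\sum_i\mathsf a(\bar X_i)$. At each time the points
$\bar X_i(t)$ are independent with law $\rho(t)$, so
\[
 \Ex\Big[\A(\bar X)-\frac1N\sum_i\mathsf a(\bar X_i)+\frac V2\Big]
 =\Big(\frac{N-1}{2N}-1+\frac12\Big)V\le0 .
\]
Combining these inequalities proves the proposition.
\end{proof}

\subsection{Control of the forces}

Proposition~\ref{prop:action} controls the velocities only in $L^2_t$. To
control them at every time, we use the density estimate.

\begin{proof}[Proof of Theorem~\ref{thm:chaos}(i)]
Write
\[
 \ddot X_i-E(t,X_i)
 =\frac1N\sum_{j\ne i}(K-K_r)(X_{ij})
 +(\chi_r*\mathcal H)(X_i)+\big((K_r-K)*\rho\big)(X_i).
\]
The first term has $L^1(0,T)$ norm at most $6\Lambda r$, by \eqref{eq:force}.
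The last term is bounded by $C\|\rho\|_\infty r$. For the middle term,
\eqref{eq:L2} and $Nr^3=1$ give
\[
 \frac1N\sum_i\int_0^T|\chi_r*\mathcal H|(X_i)\dd t
 \le\int_0^T\!\!\int(\rho_N*\chi_r)|\mathcal H|\dd x\dd t
 \le C\Big(\int_I\|\mathcal H\|_2^2\dd t\Big)^{1/2}.
\]
Hence, by Proposition~\ref{prop:action},
\begin{equation}\label{eq:residual}
 \Ex\,\frac1N\sum_i\int_0^T|\ddot X_i-E(t,X_i)|\dd t\le CN^{-1/3}.
\end{equation}

Next, $\sup_I|u_i|\le\ell^{1/2}\|\dot u_i\|_{L^2(I)}$, and
\[
 \sup_{[0,T]}|\dot u_i|\le T^{-1/2}\|\dot u_i\|_{L^2(I)}
 +\int_0^T|\ddot X_i-E(t,X_i)|\dd t
 +T\|\nabla E\|_\infty\sup_I|u_i| .
\]
Average over $i$ and take expectations. Proposition~\ref{prop:action} and
\eqref{eq:residual} bound the result by $CN^{-1/3}$. By equivariance, the
expectation is the same for every $i$, which proves \eqref{eq:rate}.

Finally, $(\bar Z_1(t),\dots,\bar Z_k(t))$ has law $f(t)^{\otimes k}$. Coupling
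it with $(Z_1(t),\dots,Z_k(t))$ gives the bound on $F_{N,k}(t)$.
\end{proof}

\subsection{The law of the initial data}

Harmonicity of $G$ also gives a volume estimate. It is the analogue of Bishop's
comparison inequality in Riemannian geometry, with the Laplacian of the
potential in place of the Ricci curvature.

\begin{lemma}[The particle Jacobian]\label{lem:bishop}
On $\mathcal M$ one has $|\det De|\le\ell^{3N}$.
\end{lemma}

\begin{proof}
Write \eqref{eq:N} as $\ddot X=\nabla W(X)$, with
$W=\frac1{2N}\sum_{i\ne j}G(X_{ij})$. Away from collisions, $\Delta W=0$. The
matrix $Y(t)=\partial X(t)/\partial\dot X(a)$ solves
\[
 \ddot Y=\nabla^2W(X)\,Y,\qquad Y(a)=0,\qquad \dot Y(a)=\mathrm{Id},
\]
and $\det De=\det Y(b)$.

By Jacobi's necessary condition, a minimizer has no conjugate point in $(a,b)$.
Thus $\det Y>0$ there. The matrix $S=\dot YY^{-1}$ is symmetric and satisfies
$\dot S+S^2=\nabla^2W(X)$. Taking traces gives
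\[
 \frac{\mathrm d}{\mathrm dt}\tr S=-\tr S^2\le-\frac{(\tr S)^2}{3N}.
\]
Since $\tr S=(\log\det Y)'$, the function $(\det Y)^{1/(3N)}$ is concave. It
vanishes at $a$ and has right derivative $1$ there. Its value at $b$ is
therefore at most $\ell$.
\end{proof}

\begin{lemma}[The mean-field Jacobian]\label{lem:mfjac}
The map $\bar e:(\bar\gamma(a),\dot{\bar\gamma}(a))\mapsto
(\bar\gamma(a),\bar\gamma(b))$, defined along characteristics, is injective and
$C^1$ on $\R^6$. It satisfies $|\det D\bar e|\ge\ell^3/\vartheta$, with
$\vartheta$ as in Theorem~\ref{thm:chaos}.
\end{lemma}

\begin{proof}
Injectivity follows from \eqref{eq:coercive}. Let $w$ solve
$\ddot w=\nabla E(t,\bar\gamma)w$ with $w(a)=0$. Split $w=w_1+\eta$, where
$w_1=(t-a)w(b)/\ell$ and $\eta\in H^1_0(I;\R^3)$. For the form
\[
 q(w,\eta)=\int_I\big(\dot w\cdot\dot\eta+\nabla E(t,\bar\gamma)w\cdot\eta\big)\dd t
\]
we have $q(w,\eta)=0$. Hence \eqref{eq:NF} gives
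\[
 \kappa\|\dot\eta\|_2^2\le q(\eta,\eta)=-q(w_1,\eta)\le C|w(b)|\,\|\dot\eta\|_2 .
\]
It follows that $\sup_I|w|\le C|w(b)|$. The equation for $w$ then gives
$|\dot w(a)|\le C|w(b)|$. This bounds $|\det D\bar e|$ from below, uniformly in
the characteristic.

Now suppose that $\beta^2:=\ell^2\|\nabla E\|_\infty\le1$. Picard iteration
gives
\[
 |w(b)-\ell\dot w(a)|\le\ell\Big(\frac{\sinh\beta}\beta-1\Big)|\dot w(a)|
 \le\frac{\beta^2}5\,\ell\,|\dot w(a)|.
\]
So we may take $\vartheta=(1-\beta^2/5)^{-3}\le1+C\beta^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chaos}(ii)]
The map $\Psi:(z_1,\dots,z_N)\mapsto Z(0)$ is the composition of four injective
Borel maps. In order, they are the mean-field flow from $0$ to $a$, the map
$\bar e^{\otimes N}$, the selection $\mathsf s$, and the $N$-body flow from $a$
to $0$. The two flows preserve Lebesgue measure.

For a Borel set $B$, we have $\mathsf s^{-1}(B)\subset e(B\cap\mathcal M)$. The
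area formula and Lemma~\ref{lem:bishop} give
$|\mathsf s^{-1}(B)|\le\ell^{3N}|B|$. By Lemma~\ref{lem:mfjac}, taking
preimages under $\bar e^{\otimes N}$ multiplies measure by at most
$(\vartheta/\ell^3)^N$. Therefore
\[
 |\Psi^{-1}(B)|\le\vartheta^N|B| .
\]
Since $\Psi$ is injective, the image of $f_0^{\otimes N}$ under $\Psi$ has a
density bounded by $\vartheta^Nf_0^{\otimes N}\circ\Psi^{-1}$ on the range of
$\Psi$. This is \eqref{eq:density}.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:classical}]
The classical solution exists for all real times, and $\rho$, $E$ and
$\nabla E$ are continuous and bounded on compact time intervals \cite{Pf,Rein}.
The first condition in \eqref{eq:suff} holds when $\ell$ is small.

For the second assertion, let $\tilde f$ be the solution with datum
$\lambda^{-2}g$, and let $\tilde E$ be its field. The small-data theorem of
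Bardos and Degond \cite{BD} (see also \cite{Rein}) gives
$\|\nabla\tilde E(s)\|_\infty\le\varepsilon_\lambda(1+|s|)^{-5/2}$, where
$\varepsilon_\lambda\to0$ as $\lambda\to\infty$. The function
\[
 f(t,x,v)=\lambda^{-1}\tilde f(\lambda t,x,v/\lambda)
\]
solves \eqref{eq:VP} with the stated datum, and its field is
$\lambda^2\tilde E(\lambda t,x)$. With $\tau=1/\lambda$,
\[
 \int_{-\tau}^\infty(t+\tau)\|\nabla E(t)\|_\infty\dd t
 =\int_{-1}^\infty(s+1)\|\nabla\tilde E(s)\|_\infty\dd s
 \le C\varepsilon_\lambda .
\]
For large $\lambda$, the second condition in \eqref{eq:suff} therefore holds
for every $T$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:entropy}]
By \eqref{eq:density} and \eqref{eq:rate},
\[
 H(F_N\,|\,f_0^{\otimes N})
 \le N\log\vartheta+\sum_i\Ex\big[\log f_0(z_i)-\log f_0(Z_i(0))\big]
 \le N\log\vartheta+CN^{2/3}.
\]

Let $\Omega_N$ be the set of initial data that generate a collision-free
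solution with $\sup_{[0,T]}W_1(\mu_N(t),f(t))\le\varepsilon$. The
characteristic flow of $f$ is Lipschitz. The law of large numbers in $W_1$ and
\eqref{eq:rate} therefore give $F_N(\Omega_N)\to1$. The entropy inequality
\[
 F_N(\Omega_N)\log\frac1{f_0^{\otimes N}(\Omega_N)}
 \le H(F_N\,|\,f_0^{\otimes N})+\log2
\]
completes the proof.
\end{proof}

\end{document}
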